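\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hopf}{Hopf}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Int}{Int}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}

\title[Hamiltonian loops on a toric threefold]{Open Gromov--Witten invariants and Hamiltonian loops on a toric threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

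\begin{document}

\begin{abstract}
We show that the fundamental group of the Hamiltonian diffeomorphism group of a closed simply connected symplectic manifold need not be finitely generated. It has infinite rank for many toric K\"ahler forms on $(\CP^2\#2\overline{\CP}{}^2)\times S^2$, and there are toric examples in every even dimension at least six. On these manifolds the group of homologically trivial symplectomorphisms has infinitely many components, and the toric actions fall into infinitely many Hamiltonian conjugacy classes. Neither happens for toric four-manifolds. Our loops are conjugates of one circle action by Dehn twists about nullhomologous Lagrangian spheres, which are smoothings of Lagrangians with $T^2$-cone points. We compute the leading open Gromov--Witten invariant of each sphere modulo two, and show that it controls the Hopf invariants of the families of rational curves created by the twist.
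\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gromov~\cite{Gro85} proved that the symplectomorphism groups of $\CP^2$ and of the monotone $S^2\times S^2$ have the homotopy types of compact Lie groups. His method has since been extended to many other rational surfaces~\cite{AM00,AP13,LLW22}, where the low-degree topology of these groups is governed by finitely many classes of negative spheres. In particular, Li--Li--Wu~\cite{LLW22} showed that on every toric four-manifold the group $\Symp_h$ of symplectomorphisms acting trivially on homology is connected.

Much less is known in higher dimensions. The most studied invariant is the abelian group $\pi_1\Ham(M,\omega)$, which classifies Hamiltonian fibrations over $S^2$ and is the domain of the Seidel representation~\cite{Sei97}. If $M$ is closed, simply connected and of even dimension at least six, then all homotopy groups of $\Diff(M)$ are finitely generated~\cite{BKK24}. Two basic questions on the symplectic side have, to our knowledge, remained open. Is $\pi_1\Ham(M,\omega)$ finitely generated for every closed simply connected $M$? Is $\Symp_h(M,\omega)$ connected for every toric manifold?

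We answer both questions in the negative. Let $(x,y,z)$ be affine coordinates on $(\CP^1)^3$, and let $X$ be the blowup of $(\CP^1)^3$ along the curve $C=\{x=y=0\}$. This is the toric Fano threefold $(\CP^2\#2\overline{\CP}{}^2)\times\CP^1$. The group $H^2(X;\Z)$ has a basis consisting of the pullbacks $h_1,h_2,h_3$ of the point classes and the exceptional divisor $E$. For $a$ in the cone
\[
\mathcal{C}\coloneqq\{a=(a_1,a_2,a_3,\lambda)\in\R^4 : a_i>2\lambda>0\text{ for all }i\},
\]
let $\omega_a$ be a toric K\"ahler form in the class $\sum a_ih_i-\lambda E$. We call $a\in\mathcal{C}\cap\Z^4$ \emph{admissible} if
\[
\gcd(a_1-2\lambda,\,a_2-2\lambda,\,a_3-2\lambda)=1.
\]
Let $\gamma$ be the Hamiltonian circle action which rotates $x$. Throughout the paper, $\mathcal{C}'$ is an arbitrary closed cone contained in $\mathcal{C}\cup\{0\}$, and lines in $\CP^k$ have area one.

\begin{theorem}\label{main1}
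For all but finitely many admissible $a\in\mathcal{C}'$, the group $\pi_1\Ham(X,\omega_a)$ has infinite rank. More precisely, the conjugates of $\gamma$ by Dehn twists generate a subgroup of infinite rank. The group $\pi_1\Ham(X\times\CP^k)$ also has infinite rank for every $k$.
\end{theorem}

\begin{theorem}\label{main2}
For the same $a$ and every $k\geq0$, the abelianization of $\pi_0\Symp_h(X\times\CP^k)$ has infinite rank, and $\pi_0\Symp(X\times\CP^k)$ is not finitely generated.
\end{theorem}

For example, one can take $a=(3N,3N,3N+1,N)$ with $N$ large.

\begin{corollary}\label{maincor}
For the same $a$, the following hold for $(X,\omega_a)$.
\begin{itemize}
\item[(i)] There are infinitely many conjugacy classes of $3$-tori in $\Ham(X,\omega_a)$.
\item[(ii)] The kernels of the Seidel representation and of $\pi_1\Ham\to\pi_1\Diff$ have infinite rank.
\item[(iii)] The kernel of $\pi_0\Symp\to\pi_0\Diff$ is not finitely generated.
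\item[(iv)] The Lagrangian spheres in $X$ fall into infinitely many orbits under $\Symp(X,\omega_a)$.
\end{itemize}
\end{corollary}

\subsection{Background on finiteness for symplectomorphism groups}
Sheridan--Smith~\cite{SS20} and Smirnov~\cite{Smi22} found K3 surfaces with infinitely generated symplectic Torelli group. Du~\cite{Du24} used Seiberg--Witten theory to find infinitely generated homotopy groups in even degrees, for irrational forms on blowups of Calabi--Yau surfaces. McDuff~\cite{McD08} showed that the rank of $\pi_1\Ham$ of a small blowup can be large, with lower bounds coming from the second homology. Anjos--Leclercq~\cite{AL17} found essential loops in the kernel of the Seidel representation.

Keating--Smith~\cite{KS23} proved that the compactly supported symplectic mapping class group of a Stein threefold can be infinitely generated. They also found a Stein domain with infinitely many orbits of Lagrangian spheres, answering a folk question attributed to Fukaya. Part (iv) of Corollary~\ref{maincor} gives a closed example. Part (i) contrasts with the finiteness of the set of toric actions up to conjugation by the full symplectomorphism group~\cite{KKP07,McD11}.

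\subsection{Lagrangian spheres near an anticanonical surface}
Our starting point is the work of Haney~\cite{Han24}. He builds a singular Lagrangian in the quintic whose singularities are Harvey--Lawson cones, and fills in the cone points with Aganagic--Vafa solid tori~\cite{AV00}. He then reads the open Gromov--Witten invariants of a nullhomologous combination of the resulting branes as a secondary invariant, namely a normal function. We use both halves of this idea in a setting with no third cohomology, where Hopf invariants take the place of the Abel--Jacobi map. We do not need mirror symmetry or the foundational assumptions of~\cite{Han24}.

Our Lagrangians are circle bundles, as in~\cite{BC01}, over Lagrangian spheres in an anticanonical K3 surface $Y\subset X$. Each is close to a Lagrangian with cone points over $T^2$, and each solid torus filling a cone point bounds one small disk. Because the K3 lattice is indefinite, infinitely many classes arise in this way, although $X$ itself contains curves of area one in only finitely many classes.

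\begin{theorem}[Summary of Propositions~\ref{spheres} and~\ref{disks}]\label{introdisks}
For infinitely many $\beta\in H_2(X;\Z)$ with $\omega_a(\beta)=1$ and $c_1(\beta)=0$, there is a Lagrangian sphere $L_\beta\subset X$ which bounds an odd number of $J$-holomorphic disks of class $\beta$. Here $J$ can be joined to the toric complex structure by a path along which no sphere of class $\beta$ is holomorphic.
\end{theorem}

\subsection{Open Gromov--Witten invariants and Hopf invariants}
By Fukaya's wall-crossing formula~\cite{Fuk11}, the number of disks on $L$ changes when a closed curve crosses $L$. On the other hand, stretching the neck around a Lagrangian sphere removes the disks (cf.~\cite{Wel10,ES19}). So an odd number of rational curves must cross $L_\beta$ during the stretching. The Dehn twist about $L_\beta$ closes up their trajectories into loops of rational curves, and we compute the Hopf invariants of these loops in Theorem~\ref{twist}. Rotating them by a circle action gives tori of rational curves, which detect elements of $\pi_1\Ham$.

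Hopf invariants of loops of holomorphic spheres were introduced by McDuff~\cite{McD87} to distinguish cohomologous symplectic forms, and her construction was recently generalized by Smith--Ward~\cite{SW26}. Counting curves in families to study symplectomorphism groups goes back to Kronheimer~\cite{Kro98} and L\^e--Ono~\cite{LO08}; see also~\cite{RB17} for threefolds. As in~\cite{Smi22}, infinite generation follows because any one family contributes to only finitely many classes.

\begin{remark}
Integrality of $\omega_a$ ensures that curves of area one cannot break into several nonconstant components, so no virtual techniques are needed. We make no claim about irrational forms, or about the monotone form, whose class lies on the boundary of $\mathcal{C}$. The standard analytic results that we use are stated in Appendix~\ref{appendix}.
\end{remark}

\section{Lagrangian spheres in the toric threefold}\label{spheresection}

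In this section we embed a manifold with a circle action into $X$, and construct the spheres $L_\beta$ in one level set of its moment map. Let $f\in H_2(X;\Z)$ be the class of a fiber of $E\to C$. Then
\[
h_i\cdot f=0,\qquad E\cdot f=-1,\qquad c_1(X)=2(h_1+h_2+h_3)-E.
\]

\subsection{A neighborhood of an anticanonical surface}
Let $\mathcal{N}=\mathcal{O}(2,2,2)$, and let $s=xs_1+ys_2$ be a general section of $\mathcal{N}$ vanishing on $C$. Its zero set $Y$ is smooth away from $C$ by Bertini's theorem. It is smooth along $C$ because $s_1|_C$ and $s_2|_C$ are general quadratic forms, so have no common zero. Thus $Y$ is a K3 surface containing $C$. We identify $Y$ with its proper transform in $X$, which is an ample anticanonical divisor with $E|_Y=C$.

Let $V$ be the blowup of the total space of $\mathcal{N}|_Y$ along the copy of $C$ in the zero section, and let $\pi\colon V\to Y$ be the projection. We use $h_i$, $E$ and $f$ for the evident classes on $V$ as well. Scalar multiplication defines an action of $S^1=\R/\Z$ on $V$. Its fixed set consists of the proper transform of the zero section, again denoted $Y$, and a curve $\widehat{C}\cong C$. If $(c,\zeta)$ are local coordinates on $Y$ with $C=\{\zeta=0\}$, and $w$ is a fiber coordinate on $\mathcal{N}$, then $V$ has a chart $(c,v,w)$ in which
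\begin{equation}\label{chart}
\pi(c,v,w)=(c,vw),\qquad E=\{w=0\},\qquad \widehat{C}=\{v=w=0\}.
\end{equation}
The circle acts with weights $(0,-1,1)$. The proper transform of $\mathcal{N}|_C$ is $\{v=0\}$, and its complement in $V$ is the total space of $\mathcal{N}|_Y(-C)\cong K_X^{-1}|_Y$.

\begin{proposition}\label{neighborhood}
For all but finitely many $a\in\mathcal{C}'\cap\Z^4$ we have $\lambda\geq2$, and there exist:
\begin{itemize}
\item an invariant K\"ahler form $\Omega$ on $V$ in the class $\sum a_ih_i-\lambda E$, with moment map $\mu$;
\item a compact set $K\subset V$, and a symplectic embedding $\iota$ of a neighborhood of $K$ into $(X,\omega_a)$ which respects the classes $h_i$ and $E$;
\item an $\omega_a$-tame almost complex structure $J^\flat$ for which $\iota$ is holomorphic near $K$.
\end{itemize}
They have the following properties.
\begin{itemize}
\item[(i)] We have $\mu=0$ on $Y$ and $\mu=\lambda$ on $\widehat{C}$. The set $\{\mu\leq\lambda\}$ is a compact subset of $\Int K$.
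\item[(ii)] Suppose a connected compact $J^\flat$-holomorphic curve of area at most one meets $\iota(\{\mu\leq\lambda\})$ and has its boundary, if any, in this set. Then it lies in $\iota(\Int K)$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\mathcal{C}'$ has compact cross-section, it suffices to treat $a=Na'$, where $a'$ is close to a fixed $a^0\in\mathcal{C}$ and the real number $N$ is large.

Let $A$ be the blowup of the projective completion of $\mathcal{N}\to(\CP^1)^3$ along the copy of $C$ in the zero section. Let $A^\circ\subset A$ be the complement of the section at infinity. Then $V$ is a closed submanifold of $A^\circ$. Choose $\ell$ with $\lambda^0<\ell<\frac12\min a_i^0$. The toric fourfold $A$ has an invariant K\"ahler form $\Omega_{a^0}$ with moment polytope
\[
0\leq m_0\leq\ell,\qquad 0\leq m_i\leq a_i^0-2m_0\quad(i=1,2,3),\qquad m_0+m_1+m_2\geq\lambda^0 .
\]
Here $m_0$ generates scalar multiplication, and $A^\circ=\{m_0<\ell\}$. By adding small invariant closed $(1,1)$-forms, we obtain K\"ahler forms $\Omega_{a'}$ which depend continuously on $a'$ and have class $\sum a_i'h_i-\lambda'E$ on $A^\circ$. Put $\Omega=N\Omega_{a'}$, and normalize its moment map $\mu$ to vanish on $Y$. An exceptional fiber of $V$ is an invariant sphere of area $\lambda$ and weight one joining $Y$ to $\widehat{C}$, so $\mu=\lambda$ on $\widehat{C}$.

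Fix $\lambda^0<\ell_1<\ell_2<\ell$ and set $K=V\cap\{m_0\leq\ell_2\}$. For $a'$ close to $a^0$ we have $\{\mu\leq\lambda\}\subset\{m_0\leq\ell_1\}$, which gives (i).

For $t\in\C$, let $X_t\subset A^\circ$ be the proper transform of the hypersurface $\{tw=s\}$ in the total space of $\mathcal{N}$. These hypersurfaces are smooth and contain $C$, so the $X_t$ form a smooth family, with $X_0=V$. For $t\neq0$ the hypersurface is the graph of $s/t$, so $X_t\cong X$. The K\"ahler forms $\Omega|_{X_t}$ and $\omega_a$ are cohomologous, hence isotopic. For small $t$, symplectic parallel transport from $X_0$ to $X_t$ is defined near $K$, and this gives $\iota$. It respects $h_i$ and $E$ because these classes come from $A^\circ$. Let $J^\flat$ be any tame extension of the complex structure from a smaller neighborhood of $\iota(K)$.

A curve violating (ii) would cross the shell $V\cap\{\ell_1<m_0<\ell_2\}$ and have no boundary there. By the monotonicity lemma, its $\Omega_{a'}$-area in the shell is at least a constant $\hbar>0$ independent of $a'$. Hence (ii) holds once $N\hbar>1$.
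\end{proof}

From now on we fix an admissible $a$ to which Proposition~\ref{neighborhood} applies. We write $\omega=\omega_a$, and regard $K$ as a subset of $X$.

\begin{definition}\label{classes}
For $\beta\in H_2(X;\Z)$, put $b_i=h_i\cdot\beta$ and $e=E\cdot\beta$. Let $\mathcal{B}$ be the set of classes with
\[
c_1(\beta)=0,\qquad\omega(\beta)=1,\qquad b_1b_2e\neq0 .
\]
\end{definition}

\begin{lemma}\label{infinite}
The function $b_1$ is unbounded on $\mathcal{B}$. For $\beta\in\mathcal{B}$ we have $c_1(f-\beta)=1$ and $\omega(f-\beta)=\lambda-1$, and $E\cdot(f-\beta)$ is odd.
\end{lemma}

\begin{proof}
The first two conditions defining $\mathcal{B}$ say that $e=2\sum b_i$ and $\sum(a_i-2\lambda)b_i=1$. By admissibility, their solutions form an affine lattice of rank two, in a plane missing the origin. Each of $b_1$, $b_2$, $e$ vanishes on at most a line in this plane, and $b_1$ is not constant on it. Finitely many lines cannot cover the lattice, so $b_1$ is unbounded on $\mathcal{B}$. Finally, $c_1(f)=1$, $\omega(f)=\lambda$, and $E\cdot(f-\beta)=-1-e$ with $e$ even.
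\end{proof}

\subsection{Lagrangian spheres in the K3 surface}
The next two lemmas use standard facts about K3 surfaces, for which we refer to~\cite{Huy16}.

\begin{lemma}\label{roots}
Every class in $H_2(X;\Z)$ is the image of a class $\delta\in H_2(Y;\Z)$ with $\delta^2=-2$.
\end{lemma}

\begin{proof}
By the Lefschetz hyperplane theorem, $H_2(Y;\Z)\to H_2(X;\Z)$ is onto. Its kernel $T$ is therefore the orthogonal complement of a primitive sublattice of rank four, which has signature $(1,3)$ by the Hodge index theorem. So $T$ is even of signature $(2,16)$, and its discriminant group has at most four generators. An indefinite even lattice whose rank exceeds the number of generators of its discriminant group by at least three contains a hyperbolic plane~\cite[Corollary 1.13.5]{Nik79}. Thus there are $u_1,u_2\in T$ with $u_1^2=u_2^2=0$ and $u_1\cdot u_2=1$.

Take a lift $\delta'$ of the given class, and subtract multiples of $u_1$ and $u_2$ to make it orthogonal to both. Then $\delta=\delta'+u_1+mu_2$ works, where $2m=-2-\delta'^2$.
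\end{proof}

The following is well known, and we include the proof for completeness.

\begin{lemma}\label{k3sphere}
Let $\sigma$ be a K\"ahler form on $Y$. If $\delta^2=-2$ and $\sigma(\delta)=0$, then $\delta$ is represented by a $\sigma$-Lagrangian sphere.
\end{lemma}

\begin{proof}
By the local Torelli theorem, the small deformations of $Y$ on which $[\sigma]$ has type $(1,1)$ are parametrized by their periods $[\Theta]$, which fill an open subset of the quadric $\{\Theta^2=0\}$ in $\mathbb{P}([\sigma]^\perp\otimes\C)$. On these deformations $[\sigma]$ is represented by K\"ahler forms close to $\sigma$.

If $\delta'\in[\sigma]^\perp$ is integral and not a multiple of $\delta$, then $\Theta(\delta')/\Theta(\delta)$ is a nonconstant meromorphic function on the quadric. By Baire's theorem, we can choose a deformation with $\Theta(\delta)\neq0$ for which none of these ratios is real. Scale $\Theta$ so that $\Theta(\delta)$ is real. Let $\sigma'$ be the Ricci-flat K\"ahler form in the class $[\sigma]$ on this deformation. It is isotopic to $\sigma$ by Moser's theorem.

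After hyperk\"ahler rotation, we obtain a K3 surface whose holomorphic $2$-form has real and imaginary parts proportional to $\sigma'$ and $\operatorname{Im}\Theta$. Its Picard group is $\Z\delta$. By Riemann--Roch one of $\pm\delta$ is effective. An irreducible curve has square at least $-2$, so there is one of class $\pm\delta$. It is a smooth rational curve by adjunction, and $\sigma'$ vanishes on it.
\end{proof}

\subsection{Circle bundles over Lagrangian spheres}
If $L\subset X$ is a $3$-sphere, we identify $H_2(X,L;\Z)$ with $H_2(X;\Z)$. Put $\epsilon=\lambda-1>0$.

\begin{proposition}\label{spheres}
For each $\beta\in\mathcal{B}$ there is an embedded sphere $S\subset Y$, of class $f-\beta$ in $X$, such that
\[
L_\beta\coloneqq\pi^{-1}(S)\cap\mu^{-1}(\epsilon)
\]
is a Lagrangian $3$-sphere with the following properties.
\begin{itemize}
\item[(i)] The inclusion of $L_\beta$ is homotopic to the composition of a Hopf fibration $L_\beta\to S$ with the inclusion of $S$.
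\item[(ii)] The sphere $S$ meets $C$ transversely in an odd number of points.
\item[(iii)] For $p\in S\cap C$, the part $\Delta_p$ of the exceptional fiber over $p$ on which $\mu\geq\epsilon$ is a holomorphic disk of class $\beta$ with boundary on $L_\beta$.
\end{itemize}
\end{proposition}

\begin{proof}
The moment map increases strictly in the radial direction along nontrivial $\C^*$-orbits, so $\mu\geq\lambda$ on the proper transform of $\mathcal{N}|_C$. Hence $\{\mu\leq\epsilon\}$ is a disk bundle in $K_X^{-1}|_Y$. Reduction at level $\epsilon$ gives a K\"ahler form $\sigma$ on $Y$, and the Duistermaat--Heckman formula gives
\[
[\sigma]=([\omega]-\epsilon\,c_1(X))|_Y .
\]
Let $\delta$ be a lift of $f-\beta$ given by Lemma~\ref{roots}. By Lemma~\ref{infinite} we have $\sigma(\delta)=0$, so $\delta$ is represented by a $\sigma$-Lagrangian sphere $S$. A small Hamiltonian isotopy makes $S$ transverse to $C$. Since $C\cdot\delta=E\cdot(f-\beta)$ is odd, (ii) holds.

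The preimage $L_\beta$ of $S$ in the level set is Lagrangian. It bounds the disk bundle $\pi^{-1}(S)\cap\{\mu\leq\epsilon\}$, whose Euler number is $c_1(f-\beta)=1$. So $L_\beta$ is a sphere and (i) holds.

Because the Euler number is one, a fiber of this disk bundle represents $\pm[S]$ in $H_2(X,L_\beta;\Z)$. The fiber and $S$ both have $\omega$-area $\epsilon>0$, so the fiber has class $f-\beta$. Its complement $\Delta_p$ in the exceptional fiber therefore has class $\beta$.
\end{proof}

\begin{remark}
If the level $\epsilon$ is raised to $\lambda$, the circles over $S\cap C$ collapse, and each produces a cone over $T^2$. The sphere $L_\beta$ replaces these cones by solid tori whose cores bound the disks $\Delta_p$. Topologically, this is the smoothing of Harvey--Lawson cone points used in~\cite{Han24}.
\end{remark}

\section{Disks of minimal area}\label{disksection}

We now show that the $\Delta_p$ are the only disks in their class. Let $\J$ be the space of $\omega$-tame almost complex structures. Let $\J_\beta\subset\J$ be the open set of those which admit no holomorphic sphere of class $\beta$. We write $J_0$ for the toric complex structure on $X$.

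\begin{proposition}\label{disks}
For all but finitely many $\beta\in\mathcal{B}$ we have $J_0\in\J_\beta$, and the path component of $J_0$ in $\J_\beta$ contains a structure $J$ with the following property. The $J$-holomorphic disks of class $\beta$ with boundary on $L_\beta$ are exactly the $\Delta_p$, up to reparametrization, and they are regular.
\end{proposition}

\begin{proof}
Fix a path in $\J$ from $J_0$ to $J^\flat$. By (A1), it lies in $\J_\beta$ for all but finitely many $\beta\in\mathcal{B}$. Fix such a $\beta$. It suffices to find $J$ with the stated property arbitrarily close to $J^\flat$.

\emph{Step 1: the choice of $J$.} Choose a closed tubular neighborhood $U$ of $C$ in $Y$ which meets $S$ in a union of fibers. Let $J_Y$ be a generic small perturbation of the complex structure of $Y$ which is unchanged on $U$. It is tamed by $\sigma$. Disks with boundary on $S$ have Maslov index zero, so their expected dimension is $-1$. By (A3), every simple $J_Y$-holomorphic disk on $S$ lies in $U$, and hence so does every nonconstant one.

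Over $Y\setminus C$, the bundle $TV$ is the sum of $\ker d\pi$ and its $\Omega$-orthogonal complement. Keep the complex structure on the first summand, and use the lift of $J_Y$ on the second. This changes nothing over $U$. So it defines an almost complex structure on $V$ for which $\pi$ is holomorphic as a map to $(Y,J_Y)$. Let $J$ equal this structure on $K$, and interpolate to $J^\flat$ outside $K$, in such a way that $J\to J^\flat$ as the perturbation tends to zero.

If the perturbation is small enough, every $J$-holomorphic disk of class $\beta$ on $L_\beta$ lies in $K$. Otherwise a Gromov limit of such disks would contradict Proposition~\ref{neighborhood}(ii).

\emph{Step 2: classification.} Let $u$ be such a disk. The classes $h_i$ on $V$ are pulled back from $Y$, and their values on $S$ form the vector $-b=-(b_1,b_2,b_3)$. They define a homomorphism
\[
H_2(Y,S;\Z)=H_2(Y;\Z)/\Z[S]\longrightarrow\Z^3/\Z b .
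\]
This sends $[\pi\circ u]$ to the class of $b$, which is zero.

Suppose that $\pi\circ u$ is not constant. Then it lies in $U$, with boundary in a fiber of $U$, so its class is $m[C]$ for some integer $m$. The image of this class is $(0,0,m)$. Since $b_1\neq0$, we get $m=0$. Then $\pi\circ u$ has zero $\sigma$-area, a contradiction.

Thus $u$ lies in a fiber $\pi^{-1}(p)$ with $p\in S$, and in the irreducible component of that fiber which meets $L_\beta$. If $p\notin C$, the class of $u$ is a positive multiple of $f-\beta$, which is impossible since $c_1(\beta)=0$. If $p\in C$, then $u$ maps to the exceptional fiber, and covers its two halves with degrees $j,k\geq0$. Its class is $j(f-\beta)+k\beta$. Evaluating $c_1$ and $\omega$ gives $j=0$ and $k=1$, so $u$ parametrizes $\Delta_p$.

\emph{Step 3: regularity.} Near $\Delta_p$, the structure $J$ is the complex structure of $V$. In a chart~\eqref{chart} centered at $p$, we have $\Delta_p=\{c=w=0,\ |v|\leq r\}$ for some $r>0$. The linearized operator is surjective on the tangent bundle of $\Delta_p$, which has Maslov index $2$. On the normal bundle, it is the operator $\bar\partial$ on pairs of functions $(\dot c,\dot w)$ with boundary condition
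\[
(\dot c,\,v\dot w)\in T_pS\qquad\text{for }|v|=r .
\]
This problem has rank two and Maslov index $-2$, so its index is zero.

If $(\dot c,\dot w)$ is in the kernel, then $(\dot c,v\dot w)$ is a holomorphic disk in $\C^2$ with boundary on the totally real plane $T_pS$. It is therefore a constant in $T_pS$. Its value at $v=0$ lies in $T_pC$, so it vanishes by transversality. Hence the normal operator is an isomorphism.
\end{proof}

\section{Background on Hopf invariants}\label{hopfsection}

This section sets up Whitehead's integral formula for the Hopf invariant in the form that we need; compare~\cite{McD87,SW26}. Let $M$ be a closed manifold with $H^3(M;\R)=0$.

\begin{definition}
A \emph{relation} is a finite list of pairs of classes in $H^2(M;\R)$, written $q=\sum D_i\otimes D_i'$, such that $\sum D_i\cup D_i'=0$. For $\xi\in H_2(M;\Z)$, put $q(\xi)=\sum(D_i\cdot\xi)(D_i'\cdot\xi)$. We say that $q$ is \emph{$\beta$-null} if every $D_i$ and every $D_i'$ vanishes on $\beta$.
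\end{definition}

Choose closed forms $\eta_i,\eta_i'$ representing $D_i,D_i'$, and a $3$-form $\rho$ with $d\rho=\sum\eta_i\wedge\eta_i'$. Let $g\colon W\to M$ be a map from a closed oriented $3$-manifold under which all $D_i$ and $D_i'$ pull back to zero. Write $g^*\eta_i=d\theta_i$, and define
\begin{equation}\label{hopfdef}
\Hopf_q(g)\coloneqq\int_W\Bigl(\sum\theta_i\wedge g^*\eta_i'-g^*\rho\Bigr).
\end{equation}

This is independent of $\theta_i$ because $g^*\eta_i'$ is exact, and of $\rho$ because $H^3(M;\R)=0$. If $d\nu$ is added to $\eta_i$, we add $g^*\nu$ to $\theta_i$ and $\nu\wedge\eta_i'$ to $\rho$, and the integrand is unchanged. If $d\nu$ is added to $\eta_i'$, we add $\eta_i\wedge\nu$ to $\rho$, and the integrand changes by an exact form. So~\eqref{hopfdef} depends only on $q$ and $g$. It is a homotopy invariant of $g$ by Stokes' theorem, and for any diffeomorphism $\phi$ of $M$ we have
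\begin{equation}\label{natural}
\Hopf_q(\phi\circ g)=\Hopf_{\phi^*q}(g).
\end{equation}

\begin{lemma}\label{fibration}
If $g$ is the composition of a Hopf fibration $S^3\to S^2$ with a map $S^2\to M$ of class $\xi$, then $\Hopf_q(g)=\pm q(\xi)$.
\end{lemma}

\begin{proof}
Here $g^*\rho=0$. We can take $\theta_i$ to be $(D_i\cdot\xi)$ times a fixed connection form with fiber integral $\pm1$, plus a form pulled back from $S^2$. Now integrate over the fibers.
\end{proof}

By a \emph{family of $\beta$-spheres} over a compact manifold $B$, we mean an oriented $S^2$-bundle $p\colon\mathcal{U}\to B$ with a smooth map $\ev\colon\mathcal{U}\to M$ which has class $\beta$ on each fiber.

\begin{lemma}\label{kappa}
Let $q$ be $\beta$-null. For each family of $\beta$-spheres there is a unique class $\kappa_q\in H^1(B;\R)$ whose value on a loop is the Hopf invariant of the family over that loop. It is natural under pullback of families.
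\end{lemma}

\begin{proof}
By the Gysin sequence, we can write $\ev^*\eta_i=p^*\chi_i+d\theta_i$ and $\ev^*\eta_i'=p^*\chi_i'+d\theta_i'$, with $\chi_i$ and $\chi_i'$ closed. The form
\[
\sum\bigl(\theta_i\wedge\ev^*\eta_i'+p^*\chi_i\wedge\theta_i'\bigr)-\ev^*\rho
\]
has differential $-p^*\sum\chi_i\wedge\chi_i'$. Its integral over the fibers is therefore a closed $1$-form on $B$. The $2$-forms $\chi_i$ pull back to zero on any loop, so the periods of this $1$-form are given by~\eqref{hopfdef}. Uniqueness and naturality are clear.
\end{proof}

\begin{lemma}\label{orbit}
Suppose that $M$ is simply connected and $q$ is $\beta$-null. Let $\gamma$ be a circle action with generator $Z$. Choose $\eta_i$, $\eta_i'$ and $\rho$ invariant, and write $i_Z\eta_i=-dH_i$ and $i_Z\eta_i'=-dH_i'$. Then for any $u\colon S^2\to M$ of class $\beta$, the map $g(t,\cdot)=\gamma_t\circ u$ on $S^1\times S^2$ has Hopf invariant
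\[
O_q(\gamma)\coloneqq\int_\beta\Bigl(\sum(H_i\eta_i'+H_i'\eta_i)-i_Z\rho\Bigr).
\]
\end{lemma}

\begin{proof}
The integrand is closed by Cartan's formula. Write $u^*\eta_i=d\nu_i$. Then $g^*\eta_i=u^*\eta_i+dH_i\wedge dt$, so we can take $\theta_i=\nu_i+H_i\,dt$. Also $g^*\rho=dt\wedge u^*i_Z\rho$. Substitute into~\eqref{hopfdef}, and use $\int_{S^2}\nu_i\wedge dH_i'=\int_{S^2}H_i'\,u^*\eta_i$.
\end{proof}

\section{Open Gromov--Witten invariants and Dehn twists}\label{twistsection}

In this section $(M,\omega)$ is a closed symplectic manifold of dimension $2n\geq6$, with $[\omega]$ integral and $H^3(M;\R)=0$. We fix $\beta\in H_2(M;\Z)$ with $\omega(\beta)=1$ and $c_1(\beta)=0$, and define $\J_\beta\subset\J$ as in \S\ref{disksection}. We also fix $\alpha\in H^{2n-4}(M;\R)$, taking $\alpha=[\omega]$ when $n=3$.

\subsection{Invariants of symplectomorphisms and of loops}
Let $q_0,\ldots,q_j$ be $\beta$-null relations, where $j=0$ or $1$. Since $\J$ is contractible, any smooth map $S^j\to\J_\beta$ extends to a regular family $D^{j+1}\to\J$. By (A2), the holomorphic spheres of class $\beta$ then form a family $p\colon\mathcal{U}\to\M$ over a closed oriented manifold of dimension $2n-5+j$. Consider the number
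\begin{equation}\label{invariant}
\int_{\mathcal{U}}p^*(\kappa_{q_0}\cup\cdots\cup\kappa_{q_j})\cup\ev^*\alpha .
\end{equation}
When $n=3$, it equals $\int_\M\kappa_{q_0}\cup\cdots\cup\kappa_{q_j}$.

Any two extensions are joined by a regular homotopy relative to the boundary. This gives a compact cobordism of families, over which the classes $\kappa_q$ extend by Lemma~\ref{kappa}. Attaching a homotopy in $\J_\beta$ along the boundary adds no spheres. So~\eqref{invariant} depends only on the homotopy class of the map $S^j\to\J_\beta$.

\begin{definition}\label{phidef}
Let $J\in\J_\beta$. For $\phi\in\Symp_h(M,\omega)$, let $\Phi^0_{\beta,q}(\phi)$ be the number~\eqref{invariant} for a path from $J$ to $\phi_*J$. For a loop $\psi=\{\psi_t\}$ in $\Ham(M,\omega)$, let $\Phi^1_{\beta,q_0,q_1}(\psi)$ be the number~\eqref{invariant} for a disk bounded by the loop $(\psi_t)_*J$.
\end{definition}

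\begin{lemma}\label{homomorphisms}
These numbers depend on $J$ only through its path component in $\J_\beta$. They define homomorphisms from $\pi_0\Symp_h$ and $\pi_1\Ham$ to $\R$. For fixed $J$ and a fixed element of either group, they vanish for all but finitely many $\beta$, whatever relations are used.
\end{lemma}

\begin{proof}
Dependence only on homotopy classes was shown above. A path from $J$ to $(\phi\phi')_*J$ is obtained by concatenating a path from $J$ to $\phi_*J$ with the image under $\phi$ of a path from $J$ to $\phi'_*J$. Hence $\Phi^0$ is additive, by~\eqref{natural}. Additivity of $\Phi^1$ follows by taking boundary connected sums of disks. By (A1), a fixed path or disk in $\J$ lies in $\J_\beta$ for all but finitely many $\beta$ of area one, which gives the last assertion.
\end{proof}

\begin{proposition}\label{conjugate}
Suppose that $n=3$ and $M$ is simply connected. Let $\gamma$ be a Hamiltonian circle action preserving $J$, and let $\phi\in\Symp_h$. Then
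\[
\Phi^1_{\beta,q_0,q_1}(\phi\gamma\phi^{-1})=\pm\bigl(O_{q_0}(\gamma)\,\Phi^0_{\beta,q_1}(\phi)-O_{q_1}(\gamma)\,\Phi^0_{\beta,q_0}(\phi)\bigr).
\]
\end{proposition}

\begin{proof}
Put $\psi_t=\phi\gamma_t\phi^{-1}$. Choose a regular path $J(r)$ from $J$ to $\phi_*J$ which is constant near $r=1$, and let $\M$ be its moduli space, a finite union of oriented circles. Since $\psi_t$ preserves $\phi_*J$, the structures $(\psi_t)_*J(r)$ form a disk bounded by $(\psi_t)_*J$.

This disk is regular, and $(t,u)\mapsto\psi_t\circ u$ identifies its moduli space with $S^1\times\M$. The orientations agree up to an overall sign, by their naturality. By~\eqref{natural} and Lemma~\ref{orbit} applied to $\phi^{-1}\circ u$, the class $\kappa_q$ takes the value $O_q(\gamma)$ on every circle $S^1\times\{u\}$. Its value on $\{0\}\times\M$ is $\Phi^0_{\beta,q}(\phi)$. The result is now the formula for the cup product on a torus, summed over the components of $\M$.
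\end{proof}

\subsection{Wall-crossing and neck stretching}
For the rest of this section, $n=3$ and $L\subset M$ is a Lagrangian sphere. Then $\omega$ is integral on $H_2(M,L;\Z)=H_2(M;\Z)$. By (A3), all holomorphic disks of class $\beta$ are simple.

The next lemma is the lowest-order case of Fukaya's wall-crossing formula~\cite{Fuk11}, taken modulo two.

\begin{lemma}\label{wallcrossing}
Let $J,J'\in\J$. Suppose that for both structures all disks and spheres of class $\beta$ are regular, and no such sphere meets $L$. For a generic path from $J$ to $J'$, let $\ev\colon W\to M$ be the total space of its family of $\beta$-spheres. Then the numbers of disks of class $\beta$ for $J$ and for $J'$ differ modulo two by the intersection number $W\cdot L$.
\end{lemma}

\begin{proof}
For a generic path, $\ev$ is transverse to $L$. Moreover, the disks of class $\beta$ form a $1$-manifold $\mathcal{D}$ whose boundary consists of the disks for $J$ and $J'$. We must count the ends of $\mathcal{D}$. Equivalently, we count the ends of the circle bundle $\mathcal{D}_1\to\mathcal{D}$ of disks with one boundary marked point.

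A stable map of area one has exactly one nonconstant component. So a point added to $\mathcal{D}_1$ in the Gromov compactification is a constant marked disk, attached at an interior node to a $\beta$-sphere through $L$. These configurations correspond to the points of $\ev^{-1}(L)$. They are transversely cut out in the parametrized problem, because constant disks are regular and $\ev$ is transverse to $L$. By (A4), each has a deleted neighborhood in $\mathcal{D}_1$ which is a punctured $2$-disk, and so each accounts for exactly one end.
\end{proof}

Choose a metric on $L$ which is close to a round one and has only nondegenerate closed geodesics. Every closed geodesic is then longer than the distance to its first two conjugate points, counted with multiplicity, so it has Morse index at least two. Let $N\subset M$ be a Weinstein neighborhood given by a disk cotangent bundle of this metric. Let $N_0\subset\Int N$ be a smaller closed tubular neighborhood of $L$, and let $\tau_L$ be a Dehn twist supported in $\Int N_0$.

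\begin{lemma}\label{stretching}
There is a structure $J'\in\J$ with no disk of class $\beta$ on $L$, and a path from $J'$ to $(\tau_L)_*J'$ which is constant outside $N_0$, such that no sphere of class $\beta$ along the path meets $N_0$. We may assume that all $J'$-holomorphic spheres of class $\beta$ are regular.
\end{lemma}

\begin{proof}
Stretch the neck along $\partial N$, starting from a compatible structure which is generic outside $N$. This gives structures $J^R$ whose restrictions to $N_0$ do not depend on $R$. Fix a path of compatible structures on $N_0$ from this restriction to its image under $\tau_L$, constant near $\partial N_0$. It defines a path from $J^R$ to $(\tau_L)_*J^R$ for each $R$.

Suppose that for a sequence $R\to\infty$ there is either a disk of class $\beta$ for $J^R$, or a sphere of class $\beta$ along the path which meets $N_0$. By (A5), a subsequence converges to a holomorphic building. Each component in $M\setminus L$ has positive integral area, so there is exactly one. It has class $\beta$, and it is simple because it has area one. It has at least one puncture, since the building is connected and meets $N_0$. By (A5) its expected dimension is at most $2c_1(\beta)-2=-2$, which contradicts genericity.

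So $J'=J^R$ satisfies the first assertion for large $R$. By Gromov compactness, this assertion survives a small perturbation outside $N_0$, and such a perturbation makes the $\beta$-spheres regular.
\end{proof}

\subsection{A Picard--Lefschetz formula for Hopf invariants}
Assume now that $H_3(M;\Z)=0$, so that $\tau_L\in\Symp_h$.

\begin{theorem}\label{twist}
Let $J\in\J_\beta$. Suppose that the $J$-holomorphic disks of class $\beta$ on $L$ are regular and odd in number. Then there is an odd integer $m$ such that
\[
\Phi^0_{\beta,q}(\tau_L)=m\cdot\Hopf_q(L)
\]
for every $\beta$-null relation $q$.
\end{theorem}

\begin{proof}
Write $\tau=\tau_L$, and take $J'$ from Lemma~\ref{stretching}. Choose a generic path from $J$ to $J'$, constant near its ends, and let $\ev\colon W\to M$ be its family of $\beta$-spheres. The boundary of $W$ consists of the $J'$-holomorphic spheres, which avoid $N_0$. By Lemma~\ref{wallcrossing}, $W\cdot L$ is odd.

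Form a path from $J$ to $\tau_*J$ in three stages. First follow the chosen path to $J'$, then the path of Lemma~\ref{stretching} to $\tau_*J'$, and then the image under $\tau$ of the first stage, in reverse. The spheres do not move during the second stage. So the whole path is regular, and the total space of its family is
\[
\mathcal{U}=W\cup(\partial W\times[0,1])\cup(-W).
\]
The evaluation map is $\ev$ on the first piece and $\tau\circ\ev$ on the last. On the middle piece it factors through $\partial W$. By Lemma~\ref{kappa}, $\Phi^0_{\beta,q}(\tau)$ is the Hopf invariant of $\mathcal{U}\to M$.

Since $H^2(N;\R)=0$, we can choose the forms $\eta_i,\eta_i'$ to vanish on $N_0$. They are then $\tau$-invariant, $\rho$ is closed on $N_0$, and $\Hopf_q(L)=-\int_L\rho$.

The form $\ev^*\eta_i$ is exact on $W$, because $q$ is $\beta$-null. Choose a primitive $\theta_i$ which is pulled back from $\partial W$ on a collar. Use it on both copies of $W$, and extend it constantly over the middle piece. In~\eqref{hopfdef} the middle piece contributes nothing, and the terms containing $\theta_i$ cancel between the two copies of $W$. Therefore
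\[
\Phi^0_{\beta,q}(\tau)=\int_W\ev^*(\tau^*\rho-\rho).
\]

The form $\tau^*\rho-\rho$ is closed and compactly supported in $\Int N_0$. If $F$ is a fiber of $N_0$, the classical Picard--Lefschetz formula says that $\tau(F)-F$ is homologous in $N_0$ to $\pm L$. So $\tau^*\rho-\rho$ represents $\pm\int_L\rho$ times the Thom class of $L$, with a sign independent of $q$. The theorem follows with $m=\pm W\cdot L$.
\end{proof}

\section{Hamiltonian loops on the toric threefold}\label{proofsection}

We return to $(X,\omega)$, which is simply connected and has no odd homology. It remains to choose relations which detect both the circle action $\gamma$ and the spheres $L_\beta$. In $H^*(X;\Z)$ we have
\[
h_1^2=h_2^2=h_1E=h_2E=0,\qquad h_1h_2=-E^2 .
\]
For $\beta\in\mathcal{B}$, with the notation of Definition~\ref{classes}, put
\[
D_1=eh_1-b_1E,\qquad D_2=eh_2-b_2E .
\]
These classes vanish on $\beta$ and satisfy
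\[
D_1^2=b_1^2E^2,\qquad D_2^2=b_2^2E^2,\qquad D_1D_2=(b_1b_2-e^2)E^2 .
\]
We thus obtain two $\beta$-null relations
\begin{align*}
q_0&=b_2^2\,D_1\otimes D_1-b_1^2\,D_2\otimes D_2,\\
q_1&=(b_1b_2-e^2)\,D_1\otimes D_1-b_1^2\,D_1\otimes D_2 .
\end{align*}

\begin{lemma}\label{values}
We have
\[
\Hopf_{q_0}(L_\beta)=0,\qquad\Hopf_{q_1}(L_\beta)=\pm b_1^2e^2,\qquad O_{q_0}(\gamma)=\pm b_1b_2^2e^2 .
\]
\end{lemma}

\begin{proof}
Since $D_i\cdot(f-\beta)=b_i$, we have $q_0(f-\beta)=0$ and $q_1(f-\beta)=-b_1^2e^2$. The first two formulas follow from Proposition~\ref{spheres}(i) and Lemma~\ref{fibration}.

For the third, we choose invariant representatives. Represent $h_1$ by the pullback $\eta_x$ of a form on the first sphere supported in $\{|x|>2\}$. Represent $h_2$ by the pullback $\eta_y$ of a form on the second sphere supported in $\{|y|>2\}$. Represent $E$ by a form $\eta_E$ supported over $\{|x|<1,\ |y|<1\}$. The functions in Lemma~\ref{orbit} can be chosen so that $H_x$ depends only on $x$ and vanishes for $|x|\leq2$, $H_y=0$, and $H_E$ vanishes outside $\{|x|<1,\ |y|<1\}$.

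Put $\eta_1=e\eta_x-b_1\eta_E$ and $\eta_2=e\eta_y-b_2\eta_E$. Then $b_2^2\eta_1^2-b_1^2\eta_2^2$ vanishes identically, so we may take $\rho=0$. The integrand in Lemma~\ref{orbit} is
\[
2b_2^2(eH_x-b_1H_E)\eta_1+2b_1^2b_2H_E\,\eta_2=2b_2^2e^2H_x\eta_x .
\]
The form $H_x\eta_x$ is pulled back from the first sphere. There $\eta_x=dH_x\wedge dt$, and $H_x$ runs from $0$ to $\pm1$, so $H_x\eta_x$ has integral $\pm\frac12$. Its integral over $\beta$ is therefore $\pm b_1/2$.
\end{proof}

Let $\mathcal{B}'\subset\mathcal{B}$ be the set of classes to which Proposition~\ref{disks} applies. It is infinite by Lemma~\ref{infinite}. For $\beta\in\mathcal{B}'$ we use the base point $J_0$ in Definition~\ref{phidef}, and write $\tau_\beta$ for the Dehn twist about $L_\beta$.

By Lemma~\ref{homomorphisms}, we may compute $\Phi^0$ with the structure $J$ of Proposition~\ref{disks} instead. For this structure $L_\beta$ bounds an odd number of disks of class $\beta$, all regular. Theorem~\ref{twist} and Lemma~\ref{values} then give
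\begin{equation}\label{phi0}
\Phi^0_{\beta,q_0}(\tau_\beta)=0,\qquad\Phi^0_{\beta,q_1}(\tau_\beta)=\pm m\,b_1^2e^2\neq0,
\end{equation}
with $m$ odd. Since $\gamma$ preserves $J_0$, Proposition~\ref{conjugate} yields
\begin{equation}\label{phi1}
\Phi^1_{\beta,q_0,q_1}(\tau_\beta\gamma\tau_\beta^{-1})=\pm m\,b_1^3b_2^2e^4\neq0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main1}]
Suppose that the loops $\tau_\beta\gamma\tau_\beta^{-1}$ generate a subgroup of finite rank. Then finitely many of them span it rationally. By Lemma~\ref{homomorphisms}, $\Phi^1_{\beta,q_0,q_1}$ vanishes on the whole subgroup for all but finitely many $\beta\in\mathcal{B}'$. This contradicts~\eqref{phi1}.

On $X\times\CP^k$, use the class $(\beta,0)$, the pullbacks of $q_0$ and $q_1$, and $\alpha=[\omega]\cup[\omega_{FS}]^k$. Take the product of a regular family of structures on $X$ with the standard structure on $\CP^k$. Spheres of class $(\beta,0)$ are constant in the second factor, so the product family is regular and its moduli space is $\M\times\CP^k$. Hence~\eqref{phi0} and~\eqref{phi1} remain true for the products of $\tau_\beta$ and $\gamma$ with the identity, and the same argument applies.
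\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemma~\ref{homomorphisms}, the maps $\Phi^0_{\beta,q_1}$ assemble into a homomorphism
\[
\Phi^0\colon\pi_0\Symp_h(X\times\CP^k)\longrightarrow\bigoplus_{\beta\in\mathcal{B}'}\R .
\]
By~\eqref{phi0}, every coordinate is nonzero on its image. So the image has infinite rank.

On a toric manifold of dimension $2n$, the quadratic form $D\mapsto\int D^2\omega^{n-2}$ is negative definite on the orthogonal complement of $[\omega]$, by the Hodge--Riemann relations. So $\Symp$ acts on the lattice $H^2$ through a finite group. Since $H^2$ generates the cohomology ring, $\Symp_h$ has finite index in $\Symp$. A finite index subgroup of a finitely generated group is finitely generated, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
(i) Let $T$ be the torus of the toric action, and consider the tori $\tau_\beta T\tau_\beta^{-1}$. Tori which are conjugate in the connected group $\Ham$ have the same image in $\pi_1\Ham$, and this image has rank at most three. By Theorem~\ref{main1}, infinitely many conjugacy classes occur.

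(ii) The Seidel representation is equivariant under conjugation, and $\tau_\beta$ acts trivially on quantum homology. So its kernel contains all the differences $[\tau_\beta\gamma\tau_\beta^{-1}]-[\gamma]$. The second assertion holds because $\pi_1\Diff(X)$ is finitely generated~\cite{BKK24}.

(iii) For a closed simply connected manifold of dimension at least six, the subgroup of $\pi_0\Diff$ acting trivially on homology is polycyclic-by-finite~\cite[Theorems 10.3 and 13.3]{Sul77}. So the image of $\pi_0\Symp_h$ in $\pi_0\Diff$ is finitely generated. If the kernel were finitely generated too, this would contradict Theorem~\ref{main2}.

(iv) For the relation $q=h_1\otimes h_1$, Lemma~\ref{fibration} gives $|\Hopf_q(L_\beta)|=b_1^2$, which is unbounded on $\mathcal{B}$. By~\eqref{natural} and the finiteness of the action of $\Symp$ on $H^2$, the function $|\Hopf_q|$ takes finitely many values on each orbit of Lagrangian spheres.
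\end{proof}

\appendix
\section{Background on holomorphic curves of minimal area}\label{appendix}

We state here the standard results used above. The manifold $(M^{2n},\omega)$ is closed, and $L$ is a closed embedded Lagrangian. In (A1) and (A2), $[\omega]$ is integral, $\omega(\beta)=1$ and $c_1(\beta)=0$.

\begin{itemize}
\item[(A1)] \emph{Compactness}~\cite[Ch.~5]{MS12}. For a compact family in $\J$, only finitely many classes of area one contain holomorphic spheres. Such spheres are simple and cannot bubble. So their parametrized moduli spaces are compact modulo reparametrization, and $\J_\beta$ is open.

\item[(A2)] \emph{Transversality for spheres}~\cite[Chs.~3 and 6]{MS12}. Consider a family in $\J$ over a compact oriented $d$-manifold which is regular near the boundary. It can be made regular by a perturbation in the interior. Its unparametrized $\beta$-spheres then form a compact manifold of dimension $2n-6+d$, with an orientation that is natural under symplectomorphisms. The universal curve is an $S^2$-bundle, and its evaluation map can be made transverse to a given submanifold.

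\item[(A3)] \emph{Structure of disks}~\cite{Laz11}. A nonconstant holomorphic disk $u$ with boundary on $L$ has the same image as a finite union of simple disks $u_i$ with boundary on $L$, and $[u]=\sum m_i[u_i]$ with integers $m_i\geq1$. Here simple means that the injective points are dense. After a generic perturbation of $J$, or of a path of structures, in an open set, all simple disks meeting that set are regular. Unparametrized disks have expected dimension $n-3$ plus their Maslov index.

\item[(A4)] \emph{Gluing at an interior node} (\cite[Ch.~10]{MS12}, \cite[Ch.~7]{FOOO09}). Consider a stable map consisting of a marked disk and a sphere joined at an interior node. Suppose that it has no automorphisms, and is an isolated, transversely cut out point of its stratum in a parametrized moduli space. Then a neighborhood of it in the compactified moduli space is homeomorphic to a disk of gluing parameters in $\C$.

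\item[(A5)] \emph{Neck stretching}~\cite{BEHWZ03,CM18,Dra04}. Let $L$ be a $3$-sphere with a metric whose closed geodesics are nondegenerate, and stretch the neck along its cosphere bundle. A sequence of spheres, or of disks on $L$, in a fixed class $\beta$ has a subsequence converging to a connected holomorphic building of genus zero. The components in $M\setminus L$ are punctured spheres of positive area, asymptotic to closed geodesics. They define classes in $H_2(M,L;\Z)=H_2(M;\Z)$ which add up to $\beta$. If $J$ is generic outside the Weinstein neighborhood, then a simple component of class $\beta'$ is regular. It moves in a family of dimension $2c_1(\beta')$ minus the sum of the Morse indices of its asymptotic geodesics.
\end{itemize}

\end{document}
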